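# The Humphreys conjecture and the tensor ideals of tilting modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected semisimple group in characteristic $p$ larger than the Coxeter number. We prove Humphreys' conjecture on support varieties of tilting modules, including its scheme-theoretic form. We also prove the conjecture of Achar, Hardesty and Riche classifying the antispherical $p$-cells. Finally, we classify the prime thick tensor ideals of tilting modules, and show that thick tensor ideals are detected by support varieties of Frobenius kernels.

## 1. Introduction

Let $G$ be a simply connected semisimple group over an algebraically closed field $k$ of characteristic $p>h$, where $h$ is the Coxeter number. Let $G_r$ be its Frobenius kernels, $\dot G=G/G_1$, and $\mathcal N\subset\dot{\mathfrak g}$ the nilpotent cone. Then $H^\bullet(G_1,k)=k[\mathcal N]$. The support variety $\mathcal V(M)\subset \mathcal N$ of a $G$-module $M$ is the support of $\operatorname{Ext}^\bullet_{G_1}(M,M)$. Its analogue for $G_r$ is denoted $\mathcal V_r(M)$.

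An *ideal* of the category $\operatorname{Tilt}(G)$ is a class of tilting modules closed under sums, summands and tensoring with tilting modules. Write $\langle T\rangle$ for the ideal generated by $T$. Two indecomposables lie in the same *cell* if they generate the same ideal. These cells correspond to the antispherical $p$-cells of the affine Weyl group [AHR2, Thm. 4.1]. A proper ideal is *prime* if it contains $T$ or $T'$ whenever it contains $T\otimes T'$.

Mautner and Riche [MR] constructed a modular version of an equivalence of Arkhipov–Bezrukavnikov–Ginzburg [ABG]. They expected it to play for reductive groups the role that [ABG] plays for quantum groups. A principal result of the quantum theory, due to Ostrik [Os] and Bezrukavnikov [Be], computes the supports of tilting modules and shows that they classify the ideals. We prove the modular counterpart.

### Previous results

A dominant weight $\lambda$ lies in the lower closure of the alcove of $w\cdot0$ for a unique $w$ in the affine Weyl group. Let $C_\lambda$ be the nilpotent orbit attached by Lusztig [Lu] to the two-sided cell of $w$. Humphreys [Hu] conjectured that $\mathcal V(T(\lambda))=\overline{C_\lambda}$.

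- Hardesty [Ha] proved this in type A.
- Achar, Hardesty and Riche [AHR1] proved the inclusion $\supset$ for $p>h$. They proved equality for $p$ above an unknown bound, and in type $C_2$ for $p>5$.
- Achar and Hardesty [AH3] proved a *relative* version, about $H^\bullet(G_1,T)$, for $p>h$. They label the indecomposable tilting modules with nonzero cohomology as $T(C,E)$. Here $C$ is a nilpotent orbit and $E$ is an indecomposable tilting module for its reductive centralizer $Z_C$.

For general $G$ and $p>h$, the original conjecture and its scheme-theoretic refinement remained open; see [AH3, §1.1] and the survey [AR2]. A classification of the cells was conjectured in [AHR2, Conj. 5.5].

### New results

**Theorem A.** *For every dominant $\lambda$, the annihilator of $\operatorname{Ext}^\bullet_{G_1}(T(\lambda),T(\lambda))$ in $k[\mathcal N]$ is the prime ideal of $\overline{C_\lambda}$. In particular $\mathcal V(T(\lambda))=\overline{C_\lambda}$, and $H^\bullet(G_1,T(\lambda))$ is a $k[\overline{C_\lambda}]$-module.*

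**Theorem B.** *Every cell contains a module $T(C,E)$, and the cell determines $C$. For fixed $C$,*
$$T(C,E')\in\langle T(C,E)\rangle\iff E'\in\langle E\rangle .$$
*Thus the cells of $G$ are in bijection with pairs consisting of an orbit $C$ and a cell of $Z_C$.*

This is the conjecture of [AHR2], and it can be iterated. A *chain* is a sequence $(x_i,\phi_i)_{i\ge0}$ of the following kind. Put $\Gamma_0=G$. Then $x_i\in\operatorname{Lie}\Gamma_i$ is nilpotent, $\phi_i$ is an associated cocharacter of $x_i$ in $\Gamma_i$, and $\Gamma_{i+1}=C_{\Gamma_i}(x_i,\phi_i)^\circ$. For dimension reasons, $x_i=0$ for large $i$. The *depth* of the chain is the least $r$ such that $\Gamma_r$ is a torus, or $\infty$ if there is none.

**Theorem C.** *The prime ideals of $\operatorname{Tilt}(G)$ are in canonical bijection with the $G$-conjugacy classes of chains. The cells are in canonical bijection with the classes of chains of finite depth.*

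**Theorem D.** *Let $T,T'$ be tilting modules, with $T$ indecomposable and in a cell of depth at most $r$. Then $T\in\langle T'\rangle$ if and only if $\mathcal V_r(T)\subset\mathcal V_r(T')$.*

Theorems A and D answer [AHR2, Problem 4.3], which asks how cells and support varieties are related. Theorem D describes the order between cells over different orbits geometrically; we do not give a combinatorial rule for it. We do not treat $p=h$, which can occur only in type A.

The main new tool is Theorem 3.3: the support variety of any module is the union of the support varieties of the terms of its minimal tilting complex. Minimal tilting complexes were used to study quantum tensor ideals by Gruber [Gr]. Our main input is the theorem of [AH3].

## 2. Notation and quoted results

All modules for groups are finite-dimensional.

### 2.1 Tilting modules

Let $\Gamma$ be a group with $\Gamma^\circ$ reductive and $p\nmid|\Gamma/\Gamma^\circ|$. A $\Gamma$-module is tilting if and only if it is tilting over $\Gamma^\circ$. Tilting modules are closed under tensor products and duals, they have no higher extensions, and $K^b\operatorname{Tilt}(\Gamma)\simeq D^b\operatorname{Rep}(\Gamma)$ [Ja, AHR3].

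A morphism is *radical* if none of its components between indecomposable summands is invertible. Each bounded complex of tilting modules is the sum of a contractible complex and a *minimal* one, whose differentials are radical.

Since $T$ is a summand of $T\otimes T^*\otimes T$, we have $\langle T\otimes T'\rangle=\langle T\rangle\cap\langle T'\rangle$. The triangle identity for duals also gives
$$T\in\langle T'\rangle\iff 1\otimes\mathrm{coev}:T\to T\otimes T'\otimes T'^*\text{ is split injective.}\tag{2.1}$$

### 2.2 Supports and orbits

Let $\mathbb G_m$ act on $\dot{\mathfrak g}$ with weight $-2$, and let $k_n$ be its character of weight $n$. For $M\in D^b\operatorname{Rep}(G)$, the graded module $\mathsf H(M)=H^\bullet(G_1,M)$ is a $\dot G\times\mathbb G_m$-equivariant coherent sheaf on $\mathcal N$. Let $\overline{\mathcal V}(M)$ be its support, so that $\mathcal V(M)=\overline{\mathcal V}(M\otimes M^*)$.

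As $\mathsf H(M\otimes X)$ is a unital $\operatorname{Ext}^\bullet_{G_1}(M,M)$-module, we have $\mathcal V(M)=\bigcup_X\overline{\mathcal V}(M\otimes X)$. So for closed $Y$, the condition $\mathcal V(M)\subset Y$ is stable under cones, summands and tensoring. We write $\mathcal I_Y$ for the ideal of tilting modules satisfying it.

For an orbit $C$, put $\partial C=\overline C\setminus C$. Choose $x\in C$ and an associated cocharacter $\phi$. The group $Z=Z_C=C_{\dot G}(x,\phi)$ is a Levi factor of $\dot G^x$, and $p\nmid|Z/Z^\circ|$. The torus $\{(\phi(t),t)\}\subset \dot G\times\mathbb G_m$ fixes $x$, and *weights* on a fibre at $x$ always refer to it. We use two facts.

- The conormal space $\mathfrak c$ of $C\subset\dot{\mathfrak g}$ at $x$ has weights $\ge2$ [AH3, §4].
- Restriction from $\dot G$ to $Z$ preserves good filtrations, hence tilting modules [AH2, Cor. 1.2].

A $Z$-module $E$, placed in weight $0$, defines an equivariant vector bundle $\underline E$ on $C$. Put
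$$\Phi(M)=\Phi_C(M)=\mathsf H(M)\otimes_{k[\mathcal N]}k_x,$$
where $k_x$ is the residue field at $x$. This is a $Z$-module graded by weight.

### 2.3 The Springer resolution

Let $\pi:\widetilde{\mathcal N}=\dot G\times^{\dot B}\dot{\mathfrak n}\to\mathcal N$ be the Springer resolution. Put $\mathcal F\{n\}=\mathcal F\otimes k_n[n]$. Hypercohomology is graded by *total degree*, the sum of the cohomological degree and the $\mathbb G_m$-degree. This grading is unchanged by $\{n\}$.

Achar and Riche [AR1] construct a triangulated functor
$$F:D^b\operatorname{Coh}^{\dot G\times\mathbb G_m}(\widetilde{\mathcal N})\to D^b\operatorname{Rep}_0(G)$$
to the extended principal block, with the following properties.

- **(F1)** $F\{1\}\cong F$, and $\bigoplus_n\operatorname{Hom}(\mathcal F,\mathcal G\{n\})\xrightarrow{\sim}\operatorname{Hom}(F\mathcal F,F\mathcal G)$.
- **(F2)** $F(\mathcal F\otimes V)\cong F\mathcal F\otimes V^{[1]}$ naturally, where $V^{[1]}$ is the pullback to $G$ of a $\dot G$-module $V$.
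- **(F3)** $F(\mathcal O(\lambda))\cong R\operatorname{Ind}_B^G(p\lambda)$.

Over $\mathbb C$ there is a functor $F_q$ with the same properties, for the adjoint group and the quantum group at a primitive $p$-th root of unity [ABG]. Each quantum tilting module $T_q(w\cdot0)$ lies in its image [Be, Thm. 2]. The support variety of $T_q(w\cdot 0)$ is the closure of the complex orbit attached to $w$ ([Be]; see [AHR2, Thm. 3.2]). Corresponding orbits over $\mathbb C$ and $k$ have the same dimension.

### 2.4 The theorem of Achar and Hardesty

The following is proved in [AH3], building on [AHR1, AH1].

- **(S1)** Each indecomposable tilting module $T$ in $\operatorname{Rep}_0(G)$ has the form $F\mathcal E_T$. There is a graded, equivariant, $k[\mathcal N]$-linear isomorphism of $\mathsf H(T)$ with the hypercohomology of $\pi_*\mathcal E_T$. The other indecomposable tilting modules have $\mathsf H(T)=0$.
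- **(S2)** The indecomposable tilting modules with $\mathsf H(T)\ne0$ are in bijection with the pairs $(C,E)$, where $E$ is an indecomposable tilting $Z_C$-module. The complex $S(C,E)=\pi_*\mathcal E_{T(C,E)}$ is supported on $\overline C$. After normalizing by a shift $\{n\}$, its restriction to $\mathcal N\setminus\partial C$ is $\underline E$. If $T(C,E)=T(\lambda)$, then $C=C_\lambda$. The trivial module gives the complex $\mathcal O_{\mathcal N}$.
- **(S3)** $\operatorname{Hom}(S(C,E),S(C',E')\{n\}[i])=0$ for all $n$ and all $i>0$.

In particular, $\overline{\mathcal V}(T(C,E))=\overline C$, and $\Phi_C(T(C,E))=E$ is concentrated in weight $0$.

### 2.5 Formal consequences

**Lemma 2.1.** *For $r\ge1$ there is a functorial isomorphism, compatible with (F1) under the forgetful maps,*
$$\operatorname{Hom}_{D^b\operatorname{Rep}(G_r)}(F\mathcal F,F\mathcal G)\cong\bigoplus_n\operatorname{Hom}_{\dot G_{r-1}\times\mathbb G_m}(\mathcal F,\mathcal G\{n\}).$$
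*The case $r=1$ also holds for $F_q$ and the small quantum group.*

*Proof.* Induction from $G_r$ to $G$, and from $\dot G_{r-1}$ to $\dot G$, is exact, and $G/G_r=\dot G/\dot G_{r-1}$. Apply (F1) and (F2) to $\mathcal F$ and $\mathcal G\otimes V$. Then take the colimit over the finite-dimensional submodules $V\subset k[\dot G/\dot G_{r-1}]$. The quantum case is identical. ∎

Let $\mathsf D=D^b\operatorname{Coh}^{\dot G\times\mathbb G_m}(\mathcal N)$. For a closed union of orbits $Y$, let $\mathsf D^Y$ consist of the complexes supported on $Y$. Then $\mathsf D/\mathsf D^Y$ is the corresponding category for $\mathcal N\setminus Y$ [AB].

By (S2) and induction on $Y$, the objects $S(C,E)\{n\}$ with $C\subset Y$ generate $\mathsf D^Y$. Let $\mathsf D^Y_{\ge a}$ be the closure under extensions and summands of their shifts $[i]$ with $i\ge a$. Define $\mathsf D^Y_{\le a}$ similarly. We omit $Y$ when $Y=\mathcal N$.

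By (S3), $\operatorname{Hom}(\mathsf D_{\le-1},\mathsf D_{\ge0})=0$. By [Bo, §4.3], each $L\in\mathsf D^Y$ lies in a triangle $L'\to L\to L''$ with $L'\in\mathsf D^Y_{\le-1}$ and $L''\in\mathsf D^Y_{\ge0}$. Hence every morphism from $\mathsf D^Y$ to $\mathsf D_{\ge0}$ factors through $\mathsf D^Y_{\ge0}$.

**Lemma 2.2.** *Let $U=\mathcal N\setminus Y$, $A\in\mathsf D$ and $K\in\mathsf D_{\ge0}$.*

*(a) A morphism $A\to K$ that vanishes on $U$ factors through an object of $\mathsf D^Y_{\ge0}$.*

*(b) If $A\in\mathsf D_{\le0}$, then $\operatorname{Hom}(A,K)\to\operatorname{Hom}(A|_U,K|_U)$ is surjective.*

*Proof.* In (a), the morphism factors through $\mathsf D^Y$, so the preceding remark applies.

For (b), a morphism over $U$ is represented by a map $A\to\operatorname{cone}(L\to K)$ with $L\in\mathsf D^Y$. By the same remark we may take $L\in\mathsf D^Y_{\ge0}$. Then $\operatorname{Hom}(A,L[1])=0$, so the map lifts to $K$. ∎

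**Corollary 2.3.** *(a) Each element of $\operatorname{Hom}_G(k,T(C,E))\subset\mathsf H(T(C,E))$ is a sum of classes of morphisms $\mathcal O_{\mathcal N}\to S(C,E)\{n\}$.*

*(b) If $T$ is tilting and $\overline{\mathcal V}(T)\subset\overline C$, then $\operatorname{Hom}_G(k,T)\to\Phi(T)^Z$ is surjective.*

*Proof.* The space $\operatorname{Hom}_G(k,T)$ consists of the invariants of degree $0$ in $\mathsf H(T)$. The classes in (a) lie in this space. By Lemma 2.1 and (F1), they span a space of the same dimension. This proves (a).

For (b) we may assume $T=T(C,E)$. A vector in $E^Z$ gives a morphism $\mathcal O\to\underline E$ on $\mathcal N\setminus\partial C$. It extends to $\mathcal O_{\mathcal N}\to S(C,E)$ by Lemma 2.2(b). ∎

## 3. Supports of minimal complexes

Let $U_C$ be the open union of the orbits whose closure contains $C$. For a complex $T^\bullet$, write $\Phi T^\bullet$ for the complex obtained by applying $\Phi$ termwise.

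**Lemma 3.1.** *Let $T^\bullet$ be a bounded complex of tilting modules representing $M$. Assume $\overline{\mathcal V}(T^i)\cap U_C\subset C$ for all $i$. Then $\mathsf H(M)|_{U_C}$ has a finite filtration whose $j$-th subquotient is the vector bundle on $C$ with fibre $H^j(\Phi T^\bullet)$, placed in weight $j$.*

*Proof.* The filtration of $T^\bullet$ by its terms gives a spectral sequence $E_1^j=\mathsf H(T^j[-j])\Rightarrow\mathsf H(M)$. Over $U_C$, the term $E_1^j$ is a vector bundle on $C$ with fibre $\Phi(T^j)$ in weight $j$, by (S1) and (S2). The differential $d_s:E_s^j\to E_s^{j+s}$ raises the degree, and hence the weight, by one. It therefore vanishes over $U_C$ for $s\ge2$. ∎

**Lemma 3.2.** *If $T^\bullet$ is a minimal complex representing $M$, then $\overline{\mathcal V}(T^i)\subset\overline{\mathcal V}(M)$ for all $i$.*

*Proof.* Let $C$ be a maximal orbit in $\bigcup_i\overline{\mathcal V}(T^i)$, and suppose $C\not\subset\overline{\mathcal V}(M)$. By Lemma 3.1, $\Phi T^\bullet$ is a nonzero bounded exact complex of tilting $Z$-modules. It is therefore contractible.

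The functor $\Phi$ sends each indecomposable summand of $T^i$ to zero or to an indecomposable. So some component $g:T'\to T''$ of the differential, between indecomposables, induces an isomorphism $\Phi(T')\to\Phi(T'')$ of nonzero modules. By the bijection in (S2), $T'\cong T''$. As an endomorphism, $g$ is not nilpotent, so it is invertible. This contradicts minimality. ∎

**Theorem 3.3.** *If $T^\bullet$ is a minimal complex representing $M\in D^b\operatorname{Rep}(G)$, then $\mathcal V(M)=\bigcup_i\mathcal V(T^i)$.*

*Proof.* The inclusion $\subset$ is clear. Let $T=T^b$ be the last nonzero term, and let $d:T^{b-1}\to T$ be the differential. Write $T^\bullet\otimes T^*$ as the sum of a minimal complex $N^\bullet$ and a contractible complex. The coevaluation is a chain map $k[-b]\to T^\bullet\otimes T^*$. Hence
$$\mathrm{coev}=\beta\alpha+(d\otimes1)\gamma$$
for some $\alpha:k\to N^b$, $\beta:N^b\to T\otimes T^*$ and $\gamma:k\to T^{b-1}\otimes T^*$.

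Under adjunction, $\beta\alpha$ corresponds to an endomorphism $1-d\gamma'$ of $T$. This is invertible because $d$ is radical. So any element of $k[\mathcal N]$ that kills $\alpha\in\mathsf H(N^b)$ kills a unit of $\operatorname{Ext}^\bullet_{G_1}(T,T)$. With Lemma 3.2, this gives
$$\mathcal V(T)\subset\overline{\mathcal V}(N^b)\subset\overline{\mathcal V}(M\otimes T^*)\subset\mathcal V(M).$$

Deleting $T^b$ leaves a minimal complex representing the cone of $T[-b]\to M$. Its support variety lies in $\mathcal V(M)$, so we conclude by induction on the length. ∎

## 4. The Humphreys conjecture

The module $D$ below plays the role of a Duflo involution in Lusztig's theory of cells.

**Lemma 4.1.** *Let $T$ be an indecomposable tilting module. There are a module $D=T(C,E)$ in the cell of $T$ and a map $\alpha:k\to D$ whose annihilator in $k[\mathcal N]$ kills $\operatorname{Ext}^\bullet_{G_1}(T,T)$. Moreover, $\mathcal V(T)=\overline C$.*

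*Proof.* Decompose $T\otimes T^*$ into indecomposables. Since $\operatorname{End}(T)$ is local, some component $k\xrightarrow{\alpha}D\to T\otimes T^*$ of the coevaluation corresponds to an automorphism of $T$. This gives the claim about annihilators. The automorphism factors through $D\otimes T$, so $\langle D\rangle=\langle T\rangle$.

Finally, $\mathcal V(T)\subset\overline{\mathcal V}(D)\subset\overline{\mathcal V}(T\otimes T^*)=\mathcal V(T)$. Since $\mathsf H(D)\neq0$, the rest follows from (S2). ∎

**Lemma 4.2.** *We have $\dim\mathcal V(F\mathcal F)=\dim\pi(\operatorname{supp}\mathcal F)$, and likewise for $F_q$.*

*Proof.* The non-equivariant algebra $\operatorname{Ext}^\bullet_{\widetilde{\mathcal N}}(\mathcal F,\mathcal F)$ is a finite $k[\mathcal N]$-module, since $\widetilde{\mathcal N}$ is smooth and $\pi$ is proper. It vanishes over an affine open set exactly when $\mathcal F$ vanishes on the preimage. So its support is $\pi(\operatorname{supp}\mathcal F)$.

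By Lemma 2.1, it has the same Hilbert series as $\operatorname{Ext}^\bullet_{G_1}(F\mathcal F,F\mathcal F)$. The Hilbert series determines the dimension of the support. ∎

**Lemma 4.3.** *Let $w$ be an element of the affine Weyl group with $\lambda=w\cdot0$ dominant. There is $M\in D^b\operatorname{Rep}(G)$ whose Euler character is $\operatorname{ch}T_q(\lambda)$ and with $\dim\mathcal V(M)\le\dim C_\lambda$.*

*Proof.* Write $T_q(\lambda)=F_q\mathcal L$. By Lemma 4.2, each cohomology sheaf $\mathcal G$ of $\mathcal L$ satisfies $\dim\pi(\operatorname{supp}\mathcal G)\le\dim C_\lambda$. We specialize $\mathcal G$ to $k$. (Change of scalars is also central to [AHR1].)

Over any field, an equivariant coherent sheaf on $\widetilde{\mathcal N}$ is a finitely generated graded $B$-equivariant module over $\mathcal O(\mathfrak n)$. Its graded character determines its class in the basis $[\mathcal O(\mu)\otimes k_n]$ of the Grothendieck group.

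The sheaf $\mathcal G$ is defined over a finitely generated field. We can pass from that field to a finite subfield of $k$ in finitely many steps, each replacing the fraction field of a discrete valuation ring $\mathbb O$ by its residue field. At each step, choose a $B\times\mathbb G_m$-stable lattice in a finite-dimensional stable generating subspace. Take the $\mathbb O[\mathfrak n]$-submodule that it generates.

The graded pieces of this submodule are free of finite rank, so reduction preserves the character. Its support is the closure of its generic support. The image of this support in $\mathfrak g_{\mathbb O}$ thus lies in the closure of the generic image. So reduction does not increase $\dim\pi(\operatorname{supp})$.

In this way each $\mathcal H^i(\mathcal L)$ gives a sheaf $\mathcal G_i$ over $k$. Put $M=\bigoplus_iF\mathcal G_i[-i]$. Its character is as claimed by (F1) and (F3), and the dimension bound follows from Lemma 4.2. ∎

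**Theorem 4.4.** *For every dominant $\lambda$, $\mathcal V(T(\lambda))=\overline{C_\lambda}$. In particular, $\mathcal V(T(C,E))=\overline C$.*

*Proof.* The support variety is constant on the lower closure of an alcove [An, Prop. 8], so we may assume $\lambda=w\cdot0$. Take $M$ from Lemma 4.3. Its character has highest weight $\lambda$, so $T(\lambda)$ occurs in its minimal complex. Theorem 3.3 gives $\dim\mathcal V(T(\lambda))\le\dim C_\lambda$.

The variety $\mathcal V(T(\lambda))$ is irreducible by Lemma 4.1, and it contains $\overline{C_\lambda}$ by [AHR1, Thm. 1.1(1)]. Hence the two are equal. The last assertion follows from (S2). ∎

## 5. The annihilator is radical

We first bound the length of minimal complexes by a tensor power argument. Ideals of morphisms like the one in the next proof are studied in [CEO].

**Lemma 5.1.** *Let $d:T\to X$ be a radical morphism of tilting modules for a connected reductive group, with $T\ne0$. Then*
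$$(d\otimes1,\,1\otimes d):T\otimes T\to(X\otimes T)\oplus(T\otimes X)$$
*is not split injective.*

*Proof.* Restricting to a summand, we may assume that $T$ is indecomposable. For indecomposable $N$, let $\epsilon_N:\operatorname{End}(N)\to k$ be the residue map.

Let $\mathcal J$ consist of the morphisms $g:A\to B$ of tilting modules such that no composite
$$T\to Y\otimes A\xrightarrow{1\otimes g}Y\otimes B\to T,\qquad Y\text{ tilting},$$
is invertible. It is closed under sums, composition and tensoring, hence under adjunction. It is also stable under the contravariant monoidal Chevalley duality $\tau$, which fixes tilting modules up to isomorphism.

If $g\notin\mathcal J$, then $g\otimes g\notin\mathcal J$, because $T$ is a summand of $T^*\otimes T\otimes T$. It therefore suffices to find $z\in\operatorname{End}(T)$ with $z\notin\mathcal J$ and $dz\in\mathcal J$. Indeed, a splitting would then give $z\otimes z\in\mathcal J$.

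If $g:Y\to k$ is not in $\mathcal J$, then $1_T\otimes g$ is split surjective. So $\mathrm{ev}:T^*\otimes T\to k$ factors through $g$. Since $\mathrm{ev}\notin\mathcal J$, its restriction $e:D\to k$ to some indecomposable summand is not in $\mathcal J$.

For every radical $r:Y\to D$ we have $er\in\mathcal J$. Otherwise $e=ers$ for some $s$, and $rs$ is nilpotent, forcing $e=0$. Applying $\tau$, we obtain $f:k\to D$ outside $\mathcal J$ such that $rf\in\mathcal J$ for every radical $r$ with source $D$.

Identify $\operatorname{Hom}(T^*\otimes T,k)$ with $\operatorname{End}(T)$. The functional $u\mapsto\epsilon_T(eu)$ on $\operatorname{Hom}(T^*\otimes T,D)$ vanishes on radical maps. It is nonzero because $\mathrm{ev}$ factors through $e$. Composition pairs $\operatorname{Hom}(Y,D)$ and $\operatorname{Hom}(D,Y)$ perfectly modulo radical maps. So there is a split injection $\iota:D\to T^*\otimes T$ with
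$$\epsilon_D(u\iota)=\epsilon_T(eu)\quad\text{for all }u.$$

For any $v:T^*\otimes X\to D$, the endomorphism of $T$ corresponding to $ev(1\otimes d)$ factors through $d$. Hence $\epsilon_D(v(1\otimes d)\iota)=0$, which shows that $(1\otimes d)\iota$ is radical. Therefore $(1\otimes d)\iota f\in\mathcal J$, whereas $\iota f\notin\mathcal J$. Take $z$ adjoint to $\iota f$. ∎

For $\Gamma$ as in §2.1 and a nonzero $\Gamma$-module $M$, let $\operatorname{ht}(M)$ be the maximum of $\langle\mu,2\rho^\vee\rangle$ over the weights $\mu$ of $M$. Here $2\rho^\vee$ is the sum of the positive coroots of $\Gamma^\circ$.

**Proposition 5.2.** *The minimal complex of $M$ is concentrated in degrees $i$ with $|i|\le\operatorname{ht}(M)/p$.*

*Proof.* By duality it suffices to bound the lowest degree, say $-a(M)$. The number $a(M)$ is the largest $i$ such that $\operatorname{Ext}^i(M,T)\neq0$ for some tilting $T$. So we may assume that $\Gamma$ is connected.

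By [Ja, II.6.20], $\operatorname{Ext}^i(L(\mu),\nabla(\nu))\ne0$ implies $pi\le\langle\mu+\rho,2\rho^\vee\rangle$. Hence $p\,a(M)\le\operatorname{ht}(M)+c$, with $c$ independent of $M$.

Lemma 5.1, applied to the first differential of the minimal complex, gives $a(M\otimes M)=2a(M)$. Thus $2^np\,a(M)\le2^n\operatorname{ht}(M)+c$ for all $n$. Let $n\to\infty$. ∎

**Lemma 5.3.** *As a $Z_C$-module, $\dot{\mathfrak g}$ has height at most $2h-2$. In particular, the Coxeter number of $Z_C^\circ$ is at most $h$.*

*Proof.* Let $\psi$ be the sum of the positive coroots of $Z^\circ$. Choose a maximal torus and positive roots of $\dot G$ for which $\psi$ is dominant. It suffices to show $\langle\alpha,\psi\rangle\le2$ for each simple root $\alpha$.

Suppose this fails for $\alpha$, and let $\omega$ be the corresponding fundamental weight. The largest $\psi$-weight of $\nabla(\omega)$ is $n=\langle\omega,\psi\rangle>0$, and $n-2$ does not occur. But $\nabla(\omega)$ has a good filtration over $Z^\circ$. Some factor has highest weight $\mu$ with $\langle\mu,\psi\rangle=n>0$. That factor has a weight $\mu-\beta$ with $\beta$ a simple root of $Z^\circ$. Its $\psi$-weight is $n-2$, a contradiction. ∎

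**Proposition 5.4.** *Let $I\subset\mathcal O_{\mathcal N}$ be the radical ideal of $\overline C$. Then $\operatorname{Hom}(I,K)=0$ for all $K\in\mathsf D^{\overline C}_{\ge0}$.*

*Proof.* We prove this for $K\in\mathsf D^Y_{\ge0}$ by induction on the closed set $Y\subset\overline C$. Let $C'$ be an open orbit in $Y$. Put $Y'=Y\setminus C'$ and $U=\mathcal N\setminus Y'$. By Lemma 2.2(a) and induction, it suffices to show that every map $I|_U\to K|_U$ is zero.

Let $J\supset I|_U$ be the ideal of $C'$ in $U$. Since $K|_U$ is supported on $C'$, the Artin–Rees lemma shows that such a map factors through $I/(I\cap J^m)$ for some $m$. This sheaf has a finite filtration by equivariant bundles on $C'$ whose fibres $P$ have a single weight $j$ and are subquotients of $\operatorname{Sym}^a\mathfrak c$, with $a\ge1$. Here $\mathfrak c$ is the conormal space of $C'$. We have $j\ge2a$, so Lemma 5.3 gives
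$$\operatorname{ht}(P)\le(2h-2)a<pj.$$

By Proposition 5.2, each of these bundles is an iterated extension of objects
$$\underline E\otimes k_j[-i]=S(C',E)\{j\}[-i-j]\big|_U,\qquad i>-j.$$
These are restrictions of objects of $\mathsf D_{\le-1}$. By Lemma 2.2(b) and (S3), they have no nonzero maps to $K|_U$. ∎

**Proof of Theorem A.** Take $D=T(C,E)$ and $\alpha$ from Lemma 4.1 for $T=T(\lambda)$. By Theorem 4.4, $C=C_\lambda$. By Corollary 2.3(a), $\alpha$ is a sum of classes of maps $\mathcal O_{\mathcal N}\to S(C,E)\{n\}$. Each of these vanishes on $I$, by Proposition 5.4.

So $I$ kills $\alpha$. It therefore kills $\operatorname{Ext}^\bullet_{G_1}(T,T)$ and its module $\mathsf H(T)$. The annihilator cannot be larger than $I$, since the support is $\overline C$. ∎

*Remark 5.5.* The construction in [AH3] starts from the vanishing of $\operatorname{Ext}^n_{\mathbb G_m\ltimes\dot G^x}(E,E'\otimes k_j)$ for tilting $E,E'$ and $n>j$. Lemma 2.1 of the arXiv text states this for every unipotent radical with positive weights. That is too general, as $SL_2\ltimes L(p)$ shows, so we check it for the groups used here.

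Repeat the proof of Lemma 5.3 with $m\phi+\psi$ dominant for $m\gg0$, using the top $\phi$-weight space of $\nabla(\omega)$. This gives $\langle\alpha,\psi\rangle\le2$ for the simple roots of $\phi$-weight $0$. The $\phi$-weight $1$ part of $\dot{\mathfrak g}$ has one $Z$-summand for each simple root of $\phi$-weight $1$. On each summand the $\psi$-weights are symmetric about $0$ and vary by at most $2(h-2)$. Together with Lemma 5.3, this shows that the $\phi$-weight $i$ part of $\dot{\mathfrak g}$ has height less than $pi$, for every $i\ge1$. By Proposition 5.2, the weight $-i$ part of $k[\dot G^x_{\rm unip}]$ has its minimal complex in degrees $\le i-1$. The normalized Hochschild complex then gives the vanishing.

## 6. Classification of cells

Fix an orbit $C$. Let $\Theta$ denote the derived fibre at $x$ of a complex on $\dot{\mathfrak g}$. If the complex equals $\underline E$ near $C$, then its derived fibre has cohomology $E\otimes\Lambda^a\mathfrak c$ in degree $-a$.

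**Lemma 6.1.** *Every indecomposable tilting $Z$-module $E$ is a summand of a $\phi$-weight space $V_j$ of some tilting $\dot G$-module $V$.*

*Proof.* The triangulated category $D^b\operatorname{Coh}^{\dot G\times\mathbb G_m}(\dot{\mathfrak g})$ is generated by the sheaves $V\otimes k_n\otimes\mathcal O$ with $V$ tilting. The weight $0$ part of $\Theta$ sends these to the tilting $Z$-modules $V_{-n}$. It sends $S(C,E)$ to $E$, since $\mathfrak c$ has positive weights. So $E$ is homotopy equivalent to a complex of sums of modules $V_j$. It is then a summand of the term in degree $0$. ∎

The next result is an analogue, for an arbitrary orbit, of Donkin's tensor product formula.

**Proposition 6.2.** *Let $T\in\mathcal I_{\overline C}$, $E\in\operatorname{Tilt}(Z)$ and $X'\in\operatorname{Tilt}(G)$. There is $T'\in\langle T\rangle$ such that*
$$\Phi(T')\cong\Phi(T)\otimes E,\qquad\Phi(T'\otimes X')\cong\Phi(T\otimes X')\otimes E.$$

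*Proof.* We may assume that $E$ is indecomposable. Choose $V$ and $j$ by Lemma 6.1. Tensoring $T$ with a tilting complex for $V^{[1]}$ gives a complex $N^\bullet$ with terms in $\langle T\rangle$ that represents $T\otimes V^{[1]}$.

Put $X=k\oplus X'^*\oplus T\oplus\bigoplus_iN^i$. Let $A$ be the weight $0$ part of the finite-dimensional algebra $\operatorname{Ext}^\bullet_{G_1}(X,X)\otimes_{k[\mathcal N]} k_x$. In this proof, an "$A$-module" is a $Z$-equivariant right $A$-module.

For $N\in\langle T\rangle$, the space $P(N)=\Phi(N\otimes X^*)$ is an $A$-module. It has weight $0$ and is tilting over $Z$. If $N$ is a summand of $X$ with idempotent $e$, then $P(N)=eA$.

Apply Lemma 3.1 to $N^\bullet\otimes X^*$. The spectral sequence is one of right $\operatorname{Ext}^\bullet_{G_1}(X,X)$-modules. Its abutment $\mathsf H(T\otimes X^*)\otimes V$ is a vector bundle on $C$ over $U_C$. Taking weight spaces in the fibre gives isomorphisms of $A$-modules
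$$H^i(P(N^\bullet))\cong P(T)\otimes V_i.$$

The terms and cohomology of $P(N^\bullet)$ are tilting over $Z$. Since tilting modules have no higher extensions, the complex is homotopy equivalent over $Z$ to its cohomology. Its cycles and boundaries are therefore $Z$-summands.

Call an $A$-module *relatively projective* if it is a summand of $Q\otimes A$ for some $Z$-module $Q$. A surjection of $A$-modules onto such a module splits as soon as it splits over $Z$. The terms and the cohomology modules of $P(N^\bullet)$ are relatively projective.

We now descend from the top degree. Suppose the cycles in degree $i$ form an $A$-summand of $P(N^i)$. Their surjection onto $H^i$ splits, so the boundaries in degree $i$ are relatively projective. The surjection of $P(N^{i-1})$ onto these boundaries then splits, so the cycles in degree $i-1$ form an $A$-summand. Hence $H^j$, and with it $P(T)\otimes E$, is an $A$-summand of $P(N^j)=eA$.

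This summand is cut out by an idempotent of $(eAe)^Z=\Phi(N^j\otimes N^{j*})^Z$. By Corollary 2.3(b), that algebra is a quotient of the finite-dimensional algebra $\operatorname{End}_G(N^j)$. Lift the idempotent, and let $T'\subset N^j$ be its image. Then $P(T')\cong P(T)\otimes E$ as $A$-modules. Multiplying by the idempotents of the summands $k$ and $X'^*$ of $X$ gives the two isomorphisms. ∎

**Proof of Theorem B.** Every cell contains some $T(C,E)$ by Lemma 4.1. Support varieties are constant on cells, so the cell determines $C$ by Theorem 4.4. By (S2), a module $T'\in\mathcal I_{\overline C}$ has $T(C,E)$ as a summand exactly when $\Phi(T')$ has $E$ as a summand.

Suppose that $E'$ is a summand of $E\otimes E''$. Proposition 6.2 gives $T'\in\langle T(C,E)\rangle$ with $\Phi(T')=E\otimes E''$. Then $T(C,E')$ is a summand of $T'$.

Conversely, suppose that $T(C,E')$ is a summand of $T(C,E)\otimes X'$. Apply Proposition 6.2 to $T(C,k)$, $E$ and $X'$. The resulting $T'$ has $\Phi(T')=E$, so $T(C,E)$ is a summand of $T'$. Therefore $E'$ is a summand of
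$$\Phi(T'\otimes X')=\Phi(T(C,k)\otimes X')\otimes E,$$
which lies in $\langle E\rangle$. ∎

Ideals are the same as downward closed sets of cells. So Theorem B says that $\Phi$ induces an order isomorphism
$$\{\text{ideals }\mathcal I:\ \mathcal I_{\partial C}\subset\mathcal I\subset\mathcal I_{\overline C}\}\xrightarrow{\ \sim\ }\{\text{ideals of }\operatorname{Tilt}(Z_C)\}.\tag{6.1}$$

For $T\in\mathcal I_{\overline C}$ and tilting $X$, the space $\Phi(T\otimes X)$ is a unital module over the algebra $\Phi(T\otimes T^*)$. It is therefore a $Z$-summand of $\Phi(T\otimes T^*)\otimes\Phi(T\otimes X)$. This gives
$$\Phi(\langle T\rangle)=\langle\Phi(T\otimes T^*)\rangle.\tag{6.2}$$

## 7. Prime ideals and chains

Write $\operatorname{Spec}\Gamma$ for the set of prime ideals of $\operatorname{Tilt}(\Gamma)$. By §2.1, a proper ideal is prime exactly when it contains one of any two ideals whose intersection it contains. The lattice of ideals is distributive. So an equivalent condition is that the ideal is not the intersection of two larger ones.

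**Lemma 7.1.** *Let $\Gamma$ be as in §2.1.*

*(a) If $\Gamma$ is connected, pullback identifies its ideals with those of the simply connected cover $\widetilde\Gamma$ of its derived group.*

*(b) In general, restriction identifies the ideals of $\Gamma$ with the $\Gamma$-stable ideals of $\Gamma^\circ$. The cells and primes of $\Gamma$ correspond to the $\Gamma$-orbits of cells and primes of $\Gamma^\circ$.*

*Proof.* (a) Indecomposable tilting modules remain indecomposable under pullback. For indecomposable $T,T'$, the two sides of (2.1) have the same central character. So that map splits over $\Gamma$ if and only if it splits over $\widetilde\Gamma$. Every cell of $\widetilde\Gamma$ is reached, since $\langle T\rangle=\langle T\otimes T^*\rangle$ and $T\otimes T^*$ descends to the adjoint group.

(b) By averaging, (2.1) splits over $\Gamma$ if and only if it splits over $\Gamma^\circ$. An indecomposable tilting $\Gamma$-module restricts to a sum of conjugates of one indecomposable, and induction shows that every indecomposable occurs. This proves the statements on ideals and cells.

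Send a prime $Q$ of $\Gamma^\circ$ to $\bigcap_g{}^gQ$, which is prime among the stable ideals. Given such a prime $P$, use Zorn's lemma to choose $Q$ maximal with $\bigcap_g{}^gQ=P$. Then $Q$ is not the intersection of two larger ideals, so it is prime. If $Q$ and $Q'$ have the same image, each contains a conjugate of the other. They are then conjugate, since $\Gamma/\Gamma^\circ$ is finite. ∎

**Proof of Theorem C.** Let $P$ be a prime of $G$. The closed unions of orbits $Y$ with $\mathcal I_Y\not\subset P$ are stable under intersection, so there is a least one. By Lemma 4.1 it is an orbit closure $\overline C$. Thus $C$ is the unique orbit with $\mathcal I_{\partial C}\subset P$ and $\mathcal I_{\overline C}\not\subset P$.

The ideal $P'=P\cap\mathcal I_{\overline C}$ is prime in the interval (6.1), and
$$P=\{T:\langle T\rangle\cap\mathcal I_{\overline C}\subset P'\}.$$
Conversely, this formula defines a prime of $G$ for each prime $P'$ of the interval. Hence $\operatorname{Spec}G=\bigsqcup_C\operatorname{Spec}Z_C$.

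The group $\dot G$ is the base change of $G$ along an automorphism of $k$. We use this to identify their nilpotent elements, subgroups and ideals. By Lemma 5.3, the hypothesis $p>h$ passes to the connected centralizers. For these groups, passing to the simply connected cover of the derived group preserves the pairs $(x,\phi)$, because $p$ is very good. Lemma 7.1 now lets us iterate. For every $r$ we obtain a canonical bijection
$$\operatorname{Spec}G\cong\{(x_0,\phi_0,\dots,x_{r-1},\phi_{r-1},Q):Q\in\operatorname{Spec}\Gamma_r\}/G.$$

So each prime determines a class of chains. Every chain is eventually zero. It remains to show that the zero ideal is the only prime with the zero chain; it is clearly one such prime.

Let $\mathrm{St}_r$ be the $r$-th Steinberg module, with $\mathrm{St}_0=k$. Suppose $P$ corresponds to $(\{0\},Q)$. Since $\mathrm{St}_{r+1}=\mathrm{St}_1\otimes\mathrm{St}_r^{[1]}$, we have $\Phi(\mathrm{St}_{r+1}\otimes\mathrm{St}_{r+1}^*)=\mathrm{St}_r\otimes\mathrm{St}_r^*$. By (6.2), $\mathrm{St}_{r+1}\in P$ if and only if $\mathrm{St}_r\in Q$. A prime with the zero chain therefore contains no $\mathrm{St}_r$.

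On the other hand, let $T\ne0$ be tilting, and let $K$ be the kernel of $T^*\otimes T\to k$. For large $r$, the module $K\otimes\mathrm{St}_r=\operatorname{Ind}_B^G(K\otimes(p^r-1)\rho)$ has a good filtration. Then $T^*\otimes T\otimes\mathrm{St}_r\to\mathrm{St}_r$ splits. So every nonzero ideal contains some $\mathrm{St}_r$. This proves the first assertion.

A cell $\mathbf c$ determines, and is determined by, the largest ideal $P_{\mathbf c}$ not containing it. This ideal is prime. By Theorem B and Lemma 7.1, a prime has this form if and only if the next prime in the iteration does.

The zero ideal has this form exactly when some cell lies in every nonzero ideal. That holds for a torus. It fails for every other connected reductive group, since the modules in $\langle\mathrm{St}_r\rangle$ have dimension divisible by $p^r$. ∎

*Example.* Let $G=SL_n$. A chain decomposes $k^n$ into tensor products $k^{a_0+1}\otimes k^{a_1+1}\otimes\cdots$, with $x_i$ acting by a single Jordan block on the $i$-th factor. By Steinberg's tensor product theorem, the primes are therefore indexed by the semisimple $n$-dimensional $SL_2$-modules. The cells are indexed by the multiplicity-free ones.

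## 8. Detection by Frobenius kernels

Write $M\preceq_rM'$ if $M$ lies in the thick triangulated tensor ideal of $D^b\operatorname{Rep}(G_r)$ generated by $M'$. By the classification of these ideals [FP, BIKP], this is equivalent to $\mathcal V_r(M)\subset\mathcal V_r(M')$. The relation is preserved by pullback along group homomorphisms.

**Proof of Theorem D.** Clearly $T\in\langle T'\rangle$ implies $T\preceq_rT'$. We prove the converse by induction on $r$, for all connected reductive groups with Coxeter number less than $p$. By Lemma 7.1(a), it suffices to treat simply connected semisimple groups. If $r=0$, the group is trivial and the claim is clear.

Let $r\ge1$. We may assume $T=T(C,E)$. Replacing $T'$ by $T\otimes T'$, we may also assume $T'\in\mathcal I_{\overline C}$. Put $E'=\Phi(T'\otimes T'^*)$. By (6.1) and (6.2), it suffices to show $E\in\langle E'\rangle$. The indecomposable summands of $E|_{Z^\circ}$ have depth at most $r-1$. So by induction and Lemma 7.1(b), it suffices to show $E\preceq_{r-1}E'$.

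Write $E\otimes E^*=\bigoplus E_i$ with each $E_i$ indecomposable. Put $D=\bigoplus T(C,E_i)$ and $\mathcal E=\bigoplus\mathcal E_{T(C,E_i)}$, so that $F\mathcal E=D$. By Theorem B, $D\in\langle T\rangle$. By Lemma 2.2(b), there is a map $f:\mathcal O_{\widetilde{\mathcal N}}\to\mathcal E$ whose adjoint $\mathcal O_{\mathcal N}\to\pi_*\mathcal E$ is given near $C$ by the coevaluation of $E$.

*Step 1: a map onto $D$ that splits over $G_r$.* Let $L$ be the complex $T'^*\otimes T'\to k$ in degrees $-1,0$, and let $\eta:k\to L$ be the inclusion. Then $\eta\otimes T'=0$. The objects of $D^b\operatorname{Rep}(G_r)$ killed by a tensor power of $\eta$ form a thick tensor ideal [Ba, §2]. Since $D\preceq_rT'$, some $\eta^{\otimes n}\otimes D$ vanishes over $G_r$.

Its fibre is a morphism $K\to D$ in $D^b\operatorname{Rep}(G)$ that is split surjective over $G_r$. Here $K$ is a bounded complex with terms in $\langle T'\rangle$. We may replace $K$ by its component in $\operatorname{Rep}_0(G)$.

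*Step 2: lifting to coherent sheaves.* Let $\mathcal C$ be the triangulated category generated by the $\mathcal E_N\{n\}$, for indecomposable $N\in\langle T'\rangle$ in $\operatorname{Rep}_0(G)$. We claim there is a map $\mathcal E\to\mathcal E'$ with cone in $\mathcal C$ such that $K\to F\mathcal E\to F\mathcal E'$ is zero.

Use induction on the length of $K$, with a triangle $K'\to K\to F\mathcal A$ in which $K'$ is shorter and $\mathcal A\in\mathcal C$. First choose $\mathcal E'$ for $K'$. Then $K\to F\mathcal E'$ factors through a map $F\mathcal A\to F\mathcal E'$. By (F1), this is a finite sum of images of maps $\mathcal A\{n\}\to\mathcal E'$. Replacing $\mathcal E'$ by the cone of their sum proves the claim.

Hence $K\to D$ factors through $F(g)$ for some $g:\mathcal K\to\mathcal E$ with $\mathcal K\in\mathcal C$. In particular, $F(g)$ is split surjective over $G_r$. By Lemma 2.1, $f$ factors through $g$ in the $\dot G_{r-1}\times\mathbb G_m$-equivariant derived category.

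*Step 3: the fibre at $x$.* Push forward to $\dot{\mathfrak g}$, precompose with $\mathcal O_{\dot{\mathfrak g}}\to\pi_*\mathcal O_{\widetilde{\mathcal N}}$, and apply $\Theta$. In $D^b\operatorname{Rep}(Z_{r-1})$ we obtain maps
$$k\to\Theta(\pi_*\mathcal K)\to\Theta(\pi_*\mathcal E)\to E\otimes E^*,$$
where the last is the projection onto weight $0$. The composite is the coevaluation. So $E$ is a summand of $\Theta(\pi_*\mathcal K)\otimes E$.

Finally, $\Theta(\pi_*\mathcal K)$ is an iterated extension of shifts of modules $\Phi(N)\otimes\Lambda^a\mathfrak c$ with $N\in\langle T'\rangle$. By (6.2), each $\Phi(N)$ lies in $\langle E'\rangle$. Therefore $E\preceq_{r-1}E'$. ∎

## References

Numbered statements in [AH3], [AHR1], [AHR2] and [Be] follow the arXiv versions.

- **[AH1]** P. Achar, W. Hardesty, *Co-t-structures on derived categories of coherent sheaves and the cohomology of tilting modules*, Represent. Theory 28 (2024).
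- **[AH2]** P. Achar, W. Hardesty, *Nilpotent centralizers and good filtrations*, Transform. Groups.
- **[AH3]** P. Achar, W. Hardesty, *Silting complexes of coherent sheaves and the Humphreys conjecture*, Duke Math. J. 173 (2024), 2397–2445.
- **[AHR1]** P. Achar, W. Hardesty, S. Riche, *On the Humphreys conjecture on support varieties of tilting modules*, Transform. Groups 24 (2019).
- **[AHR2]** P. Achar, W. Hardesty, S. Riche, *Conjectures on tilting modules and antispherical p-cells*, arXiv:1812.09960.
- **[AHR3]** P. Achar, W. Hardesty, S. Riche, *Representation theory of disconnected reductive groups*, Doc. Math. 25 (2020).
- **[AR1]** P. Achar, S. Riche, *Reductive groups, the loop Grassmannian, and the Springer resolution*, Invent. Math. 214 (2018).
- **[AR2]** P. Achar, S. Riche, *Tilting modules for reductive algebraic groups: characters and support varieties*, arXiv:2511.05063.
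- **[An]** H. H. Andersen, *Cells in affine Weyl groups and tilting modules*, Adv. Stud. Pure Math. 40 (2004).
- **[AB]** D. Arinkin, R. Bezrukavnikov, *Perverse coherent sheaves*, Mosc. Math. J. 10 (2010).
- **[ABG]** S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, *Quantum groups, the loop Grassmannian, and the Springer resolution*, J. Amer. Math. Soc. 17 (2004).
- **[Ba]** P. Balmer, *Spectra, spectra, spectra*, Algebr. Geom. Topol. 10 (2010).
- **[BIKP]** D. Benson, S. Iyengar, H. Krause, J. Pevtsova, *Stratification for module categories of finite group schemes*, J. Amer. Math. Soc. 31 (2018).
- **[Be]** R. Bezrukavnikov, *Cohomology of tilting modules over quantum groups and t-structures on derived categories of coherent sheaves*, Invent. Math. 166 (2006).
- **[Bo]** M. Bondarko, *Weight structures vs. t-structures*, J. K-Theory 6 (2010).
- **[CEO]** K. Coulembier, P. Etingof, V. Ostrik, *Tensor ideals of abelian type and quantum groups*, arXiv:2511.08859.
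- **[FP]** E. Friedlander, J. Pevtsova, *Π-supports for modules for finite group schemes*, Duke Math. J. 139 (2007).
- **[Gr]** J. Gruber, *Tensor ideals for quantum groups via minimal tilting complexes*, arXiv:2211.10037.
- **[Ha]** W. Hardesty, *On support varieties and the Humphreys conjecture in type A*, Adv. Math. 329 (2018).
- **[Hu]** J. E. Humphreys, *Comparing modular representations of semisimple groups and their Lie algebras*, in Modular Interfaces, Amer. Math. Soc., 1997.
- **[Ja]** J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.
- **[Lu]** G. Lusztig, *Cells in affine Weyl groups IV*, J. Fac. Sci. Univ. Tokyo 36 (1989).
- **[MR]** C. Mautner, S. Riche, *Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirković–Vilonen conjecture*, J. Eur. Math. Soc. 20 (2018).
- **[Os]** V. Ostrik, *Tensor ideals in the category of tilting modules*, Transform. Groups 2 (1997).
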